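# The sharp moment threshold for singularity of harmonic measure on cusped hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma<\operatorname{Isom}(\mathbb H^N)$ be geometrically finite with cusps, with critical exponent $\delta$ and maximal cusp rank $r_{\max}$. Put $\beta=2\delta-r_{\max}$, so that $\beta=N-1$ for lattices. We prove that the hitting measure of a random walk on $\Gamma$ is singular with respect to the Patterson–Sullivan measure whenever the step distribution satisfies $\liminf_{R\to\infty}R^\beta\mu(\|g\|>R)=0$ in a word metric. No other moment condition is needed. If $\mu$ also has finite first hyperbolic moment, the hitting measure has dimension less than $\delta$. The tail condition is optimal for every $\Gamma$. This gives the sharp form of a theorem of Randecker and Tiozzo, and shows that their conjecture for geometrically finite groups holds exactly when $\delta\le r_{\max}$. We also treat the other rank one symmetric spaces.

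## 1. Introduction

Let $X$ be a rank one symmetric space of noncompact type with maximal sectional curvature $-1$, for example $\mathbb H^N$. Throughout, $\Gamma<\operatorname{Isom}(X)$ is discrete, non-elementary and geometrically finite, with at least one cusp. Fix $o\in X$, write $|g|=d(o,go)$, and let $\|g\|$ be a word length. Let $\delta$ be the critical exponent and $\lambda$ the Patterson–Sullivan probability measure based at $o$. For a lattice, $\lambda$ is Lebesgue measure.

A probability measure $\mu$ on $\Gamma$ is *admissible* if its support generates $\Gamma$ as a semigroup. We write $\nu$ for the hitting measure of its random walk on $\partial X$. *Finite first moment* always means $\sum_g\mu(g)|g|<\infty$, which is weaker than a finite first word moment.

### Previous results

Singularity $\nu\perp\lambda$ was known in the following cases.

* **Non-uniform lattices in $\mathbb H^2$, with finite first word moment.** This is due to Guivarc'h–Le Jan [GL], Gadre–Maher–Tiozzo [GMT] and Bénard [B1].
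* **Non-uniform lattices in $\mathbb H^N$, $N\ge3$, with finite $k$-th word moment for some $k>N-1$ and finite exponential moment in the relative metric.** This is the theorem of Randecker–Tiozzo [RT]. The relative metric is obtained by shrinking the cuspidal horoballs to diameter one. They suggested that the exponential moment could be removed. They also conjectured a version for geometrically finite groups, with $\delta$ in place of $N-1$.
* **Geometrically finite groups with cusps, with finite superexponential word moment.** This is due to Gekhtman–Gerasimov–Potyagailo–Yang [GGPY] and Gekhtman–Tiozzo [GT]. The latter also prove strictness of the entropy–drift inequality under this assumption. Kim–Zimmer [KZ] treat more general actions under the same moment assumption.

The recent results on the singularity conjecture in [B2, KT, Bog] concern finitely supported walks, and their new cases are cocompact.

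### New results

Let $P_1,\dots,P_m$ represent the conjugacy classes of maximal parabolic subgroups, and let $\delta_j$ be the critical exponent of $P_j$. Set
$$\beta_j=2(\delta-\delta_j),\qquad \beta=\min_j\beta_j>0 .$$
In $\mathbb H^N$ the number $2\delta_j$ is the rank of the cusp, so $\beta=2\delta-r_{\max}$. For a lattice in any $X$ we have $\beta=\delta$.

Fix a $\Gamma$-invariant family $\mathcal H$ of closed horoballs centred at the parabolic points, at mutual distance at least $1$ and not containing $o$. Define
$$D(g)=\sup_{H\in\mathcal H}\exp\tfrac12\big(|g|-d(o,H)-d(go,H)\big).$$
In $\mathbb H^N$, this is comparable to one plus the largest cusp excursion of $[o,go]$ in the sense of [RT]. We always have $D(g)\le C(1+\|g\|)$.

**Theorem 1.** *Let $\mu$ be admissible, and suppose that $\nu$ is not singular with respect to $\lambda$.*

*(a) Without any moment assumption, there is $c>0$ such that for all large $R$,*
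$$\mu(D(g)>R)\ge cR^{-\beta}\qquad\text{and}\qquad\mu(\|g\|>R)\ge cR^{-\beta}.$$

*(b) If $\mu$ has finite first moment, then also $\mu(D(g)>R)\le CR^{-\beta}$.*

Thus, under a first moment, cusp tails that are too heavy force singularity, just as tails that are too light do.

**Theorem 2.** *Let $\mu$ be admissible with finite first moment, asymptotic entropy $h$, and drift $\ell$ in $X$. If $\nu\perp\lambda$, then $h<\delta\ell$. Consequently $\dim\nu<\delta$ in the visual metric.*

**Theorem 3.** *There is a probability measure $\mu$ with support $\Gamma$ such that $\nu=\lambda$ and $\mu(D(g)>R)\asymp R^{-\beta}$ as $R\to\infty$. It has finite first moment and finite exponential moment in the relative metric. If $X=\mathbb H^N$, or if $\Gamma$ is a lattice, then also $\mu(\|g\|>R)\asymp R^{-\beta}$.*

A finite $\beta$-th word moment gives $\mu(\|g\|>R)=o(R^{-\beta})$. A tail of order $R^{-\beta}$ gives finite moments of all orders below $\beta$. Also $\beta\ge1$ for lattices. The following corollaries are therefore immediate.

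**Corollary 4.** *Let $\Gamma$ be a non-uniform lattice in $\operatorname{Isom}(\mathbb H^N)$, $N\ge2$. Every admissible $\mu$ with finite $(N-1)$-th word moment has $\dim\nu<N-1$, and $\nu$ is singular with respect to Lebesgue measure. Both conclusions fail for some $\mu$ having all word moments of order less than $N-1$. The same holds for all non-uniform rank one lattices, with $\delta$ in place of $N-1$.*

**Corollary 5.** *Let $X=\mathbb H^N$. Consider the conjecture of [RT], with $\lambda$ as reference measure: a finite word moment of some order $k>\delta$, together with a finite exponential relative moment, implies $\nu\perp\lambda$. This holds for $\Gamma$ if and only if $\delta\le r_{\max}$. In every case the optimal exponent is $2\delta-r_{\max}$.*

For example, the conjecture fails for the finite-index subgroups of the Apollonian group, where $r_{\max}=1$ and $\delta\approx1.3057$.

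### Methods

As in [GL, GMT, RT], we compare cusp excursions. Instead of averaging their powers, we show that a large excursion is usually caused by one large step. The stopping argument for this is modelled on the classical inequalities of Ottaviani and Hoffmann-Jørgensen. Theorem 2 follows from a relative entropy comparison between the Green function and the Poincaré series.

Measures with $\nu=\lambda$ go back to Furstenberg [F], Lyons–Sullivan [LS] and Connell–Muchnik [CM]. The new point in Theorem 3 is the optimal tail. We use the successive subtraction scheme of [CM] and of the appendix to [LNP], with a clock that slows down in the cusps.

## 2. Preliminaries

Implied constants may depend on $\Gamma$, $o$, $\mathcal H$, the word metric and the given measure $\mu$.

### 2.1. Geometry

The Gromov product $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$ extends continuously to $x,y\in\overline X=X\cup\partial X$. Since $X$ is CAT$(-1)$, for every $z\in X$ the function $e^{-(x|y)_z}$ satisfies the triangle inequality on $\overline X$ [NS]. Put
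$$\rho(x,y)=e^{-(x|y)_o}.$$
Its restriction to $\partial X$ is the visual metric. The triangle inequality gives
$$(x|y)_o\ge\min\{(x|z)_o,(z|y)_o\}-\log2. \tag{1}$$

Let $\Lambda$ be the limit set, and let $Y$ be the union of the geodesics with endpoints in $\Gamma o\cup\Lambda$. Let $H_j\in\mathcal H$ be the horoball stabilized by $P_j$. We use three standard facts. The first expresses geometrical finiteness [Bow], and the others follow from thinness of triangles.

* **(G1)** Points of $Y$ outside the interiors of the horoballs are within bounded distance of $\Gamma o$. Points of $Y\cap\partial H_j$ are within bounded distance of $P_jo$.
* **(G2)** If $x'$ is the point of $H$ nearest to $x$, then $d(x,y)=d(x,x')+d(x',y)+O(1)$ for $y\in H$.
* **(G3)** Let $x,y\notin H$. If $[x,y]$ misses $H$, then $d(x,y)\le d(x,H)+d(y,H)+O(1)$. If it meets $H$ in a segment of length $t$, then $d(x,y)=d(x,H)+t+d(y,H)+O(1)$. A point of this segment at distance $u$ from its nearer endpoint has depth at least $u-O(1)$ in $H$.

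For $H\in\mathcal H$ with centre $\zeta_H$, put $r_H=e^{-d(o,H)}$ and
$$d_H(x,y)=\frac{r_H\,\rho(x,y)}{\rho(x,\zeta_H)\,\rho(y,\zeta_H)},\qquad x,y\in\overline X\setminus\{\zeta_H\}. \tag{2}$$
For $x\in X\setminus H$ we have $2(x|\zeta_H)_o=d(o,x)+d(o,H)-d(x,H)$. Hence
$$d_H(x,y)=\exp\tfrac12\big(d(x,y)-d(x,H)-d(y,H)\big),\qquad x,y\in X\setminus H. \tag{3}$$
This is the limit of $e^{d(z,\partial H)}e^{-(x|y)_z}$ as $z\to\zeta_H$ along a ray. So $d_H$ satisfies the triangle inequality, and $d_{gH}(gx,gy)=d_H(x,y)$. Both properties extend to boundary points by continuity.

We have $D(g)=\sup_Hd_H(o,go)$. Thus $D$ is subadditive, which gives $D(g)\lesssim1+\|g\|$. By (2), $D$ is bounded below by a positive constant. By (G3), $D(g)\asymp e^{t/2}$, where $t\ge0$ is the length of the longest horoball crossing of $[o,go]$.

Finally, define the visual balls
$$B_H(R)=\{\xi\in\partial X:\rho(\xi,\zeta_H)\le r_H/R\}.$$
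A point $\xi\ne\zeta_H$ lies in $B_H(R)$ exactly when $d_H(o,\xi)\ge R$.

### 2.2. Patterson–Sullivan theory

We use the following published results. By Selberg's lemma, torsion does not affect them.

* **(PS1)** We have $\delta_j<\delta$. For $t\ge0$, $\#\{p\in P_j:|p|\le t\}\asymp e^{\delta_jt}$ and $\#\{g\in\Gamma:|g|\le t\}\asymp e^{\delta t}$ [CI, DOP, Ro].
* **(PS2)** The measure $\lambda$ is non-atomic and ergodic. It is the weak limit, as $s\downarrow\delta$, of the probability measures giving $go$ weight proportional to $e^{-s|g|}$ [DOP, Ro]. It satisfies
$$\frac{d\,g\lambda}{d\lambda}(\xi)=e^{\delta|g|}e^{-2\delta(o|\xi)_{go}}.$$
* **(PS3)** For $H\in\Gamma H_j$ and $R\ge1$, we have $\lambda(B_H(R))\asymp r_H^\delta R^{-\beta_j}$. This is the global measure formula at a parabolic point; see [SV] for $\mathbb H^N$ and [Ne, Sc] in general.

**Lemma 6.** *(a) For each $j$ and all large $L$,*
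$$\sum_{H\in\Gamma H_j,\ d(o,H)\le L}r_H^\delta\asymp L.$$
*(b) There is $a<2\delta$ such that $\sup_{q\in Y}\sum_{g\in\Gamma}e^{-a\,d(q,go)}<\infty$.*

*Proof.* (a) By (G1), write $H=g_HH_j$ with $g_Ho$ at bounded distance from the point of $H$ nearest to $o$. Every $g\in\Gamma$ is uniquely $g_Hp$ with $H\in\Gamma H_j$ and $p\in P_j$. By (G2), $|g|=d(o,H)+|p|+O(1)$. The claim follows because (PS1) gives $\sum_{p\in P_j}e^{-\delta|p|}<\infty$ and $\sum_{|g|\le L}e^{-\delta|g|}\asymp L$.

(b) Choose $a$ with $\max\{\delta,2\delta_1,\dots,2\delta_m\}<a<2\delta$. For $q$ outside the horoballs, use (G1) and $a>\delta$. Otherwise translate so that $q\in H_j$. By (G1) and (G2), each $g$ can be written as $pg'$, with $p\in P_j$ and
$$d(q,go)=d(q,po)+|g'|+O(1).$$
If $p_0o$ is a point of $P_jo$ nearest to $q$, then $d(q,po)\ge|p_0^{-1}p|/2$. So the sum is at most a constant times $\sum_{p\in P_j}e^{-a|p|/2}\sum_{g'\in\Gamma}e^{-a|g'|}<\infty$. ∎

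### 2.3. Random walks

Let $\mu$ be admissible and let $g_1,g_2,\dots$ be independent with law $\mu$. Put $w_n=g_1\cdots g_n$ and $x_n=w_no$. The following holds without moment assumptions [MT, Theorems 1.1 and 1.2]. The sequence $x_n$ converges almost surely to a point $x_\infty\in\partial X$. Its law $\nu$ is non-atomic and is the unique stationary probability measure. There is $\kappa>0$ with $\mathbb P(|w_n|\ge\kappa n)\to1$. The same statements apply to the reflected measure $\check\mu(g)=\mu(g^{-1})$.

Either $\nu\perp\lambda$ or $\nu\sim\lambda$. Indeed, the absolutely continuous and singular parts of $\nu$ are both stationary, so one of them vanishes. If $\nu\ll\lambda$, admissibility makes $\{d\nu/d\lambda>0\}$ invariant modulo null sets, and this set is conull by ergodicity.

**Lemma 7.** *There is a function $\psi(t)\to0$ such that, for both the $\mu$-walk and the $\check\mu$-walk,*
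$$\mathbb P\big(\sup_n\,(z|x_n)_o>t\big)\le\psi(t)\qquad\text{for all }z\in\overline X.$$

*Proof.* Fix $\varepsilon>0$. Choose $r>0$ so that every Borel subset of $\partial X$ of diameter at most $4r$ has $\nu$-measure at most $\varepsilon$. Choose $n_0$, and then $t\ge-\log r$, so that with probability at least $1-\varepsilon$,
$$\rho(x_n,x_\infty)\le r\ \text{ for } n>n_0,\qquad |w_n|\le t\ \text{ for }n\le n_0 .$$
On this event, $(z|x_n)_o>t$ forces $n>n_0$, and hence $\rho(z,x_\infty)\le2r$. The last condition has probability at most $\varepsilon$. So the probability in the lemma is at most $2\varepsilon$. The argument for $\check\mu$ is the same. ∎

Put $\theta(R)=\psi(\log R)$. Since $d_H(o,x)\le e^{(\zeta_H|x)_o}$, both walks satisfy
$$\mathbb P\big(\sup_n d_H(o,x_n)>R\big)\le\theta(R)\quad\text{for all }H\in\mathcal H,\qquad\text{and}\quad\theta(R)\to0. \tag{4}$$

## 3. Proof of Theorem 1

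Define
$$Z_{R,L}(\xi)=\#\{H\in\mathcal H: d(o,H)\le L,\ \xi\in B_H(R)\}.$$
By (PS3) and Lemma 6(a), for $R\ge1$ and large $L$,
$$\int Z_{R,L}\,d\lambda\asymp LR^{-\beta}. \tag{5}$$

**Lemma 8.** *There is $c>0$ such that $\lambda(Z_{R,R^\beta}\ge1)\ge c$ for all large $R$.*

*Proof.* Put $L=R^\beta$. We use a second moment estimate, in the spirit of Sullivan's work on disjoint spheres [Su]. For $H\ne H'$,
$$\rho(\zeta_H,\zeta_{H'})^2=r_Hr_{H'}e^{d(H,H')}\ge r_Hr_{H'}.$$

Fix $H$ and an integer $n\ge0$. Consider those $H'\neq H$ for which
$$r_{H'}\le r_H,\qquad n\le d(o,H')<n+1,\qquad B_{H'}(R)\cap B_H(R)\ne\emptyset.$$
They satisfy $r_{H'}\le\rho(\zeta_H,\zeta_{H'})\le2r_H/R$, so $B_{H'}(10)\subset B_H(R/3)$. Their centres are $e^{-n-1}$-separated, so the balls $B_{H'}(10)$ are disjoint. By (PS3),
$$\sum_{H'}\lambda(B_{H'}(R))\lesssim R^{-\beta}\sum_{H'}\lambda(B_{H'}(10))\lesssim R^{-\beta}\lambda(B_H(R)).$$
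Summing over $n\le L$ and over $H$ gives
$$\int Z_{R,L}^2\,d\lambda\lesssim(1+LR^{-\beta})\int Z_{R,L}\,d\lambda\lesssim1.$$
Now apply (5) and the Cauchy–Schwarz inequality. ∎

The next lemma says that a large excursion is rarely made by small steps.

**Lemma 9.** *Let $R\ge1$ with $\theta(R)\le\frac12$. Let $U_H$ be the event that $x_\infty\in B_H(4R)$ and $d_H(x_{i-1},x_i)\le R$ for all $i\geq 1$. Then*
$$\mathbb P(U_H)\le2\theta(R)\,\nu(B_H(R)).$$

*Proof.* Almost surely $x_\infty\ne\zeta_H$. Let $\sigma$ be the first $n$ with $d_H(o,x_n)\ge2R$; note that $\sigma\ge1$. The strong Markov property, equivariance and (4) give
$$\mathbb P\big(\sigma<\infty,\ d_H(x_\sigma,x_\infty)>R\big)\le\theta(R)\,\mathbb P(\sigma<\infty).$$
On $U_H$ we have $\sigma<\infty$ and $d_H(o,x_\sigma)<3R$, so $d_H(x_\sigma,x_\infty)>R$. Therefore $\mathbb P(U_H)\le\theta(R)\mathbb P(\sigma<\infty)$.

On the other hand, if $\sigma<\infty$ and $d_H(x_\sigma,x_\infty)\le R$, then $x_\infty\in B_H(R)$. Therefore $(1-\theta(R))\mathbb P(\sigma<\infty)\le\nu(B_H(R))$. ∎

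### Proof of Theorem 1(a)

We have $\nu\sim\lambda$. Let $R$ be large, put $L=(4R)^\beta$, and let $\mathcal F$ be the finite family of horoballs with $d(o,H)\le L$. By Lemma 8 and $\lambda\ll\nu$, there is $c_0>0$, independent of $R$, such that
$$\nu\Big(\bigcup_{H\in\mathcal F}B_H(4R)\Big)\ge4c_0. \tag{6}$$

*Step 1: discard the balls where the density is large.* Call $H\in\mathcal F$ *bad* if $\nu(B_H(R))>M\lambda(B_H(R))$, and *good* otherwise. By the Vitali covering lemma, the bad balls $B_H(R)$ have a disjoint subfamily whose triples cover them all. By (PS3), tripling changes their $\lambda$-measure by a bounded factor. So the union of the bad balls has $\lambda$-measure $O(1/M)$. Since $\nu\ll\lambda$, we can fix $M$, independently of $R$, so that this union has $\nu$-measure at most $c_0$.

*Step 2: there is a large step.* By Lemma 9 and (5),
$$\sum_{H\text{ good}}\mathbb P(U_H)\le2M\theta(R)\int Z_{R,L}\,d\lambda\lesssim M\theta(R).$$
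This is at most $c_0$ for large $R$. Together with (6) and Step 1, it gives
$$\mathbb P\big(d_H(x_{i-1},x_i)>R\text{ for some }H\in\mathcal F\text{ and some }i\ge1\big)\ge2c_0. \tag{7}$$

*Step 3: the large step occurs early.* Put $n=\lceil6L/\kappa\rceil$. Each of the following events has probability tending to $1$ as $R\to\infty$.

1. $|w_n|\ge6L$.
2. $(o|x_i)_{x_n}\le L$ for all $i\ge n$. This follows from Lemma 7 and the Markov property.
3. $\rho(x_\infty,\zeta_H)\ge e^{-2L}$ for all $H\in\mathcal F$. Indeed, the exceptional set lies in $\{Z_{e^L,L}\ge1\}$, which has $\lambda$-measure $O(Le^{-\beta L})$, and $\nu\ll\lambda$.

Suppose all three occur. For $i\ge n$ we have $(x_n|x_i)_o=|w_n|-(o|x_i)_{x_n}\ge5L$. So $\rho\le2e^{-5L}$ on any pair of the points $x_i$ with $n\le i\le\infty$. In particular $\rho(x_i,\zeta_H)\ge\frac12e^{-2L}$ for these $i$ and all $H\in\mathcal F$. By (2),
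$$d_H(x_{i-1},x_i)\le8e^{-L}<R\qquad(i>n,\ H\in\mathcal F).$$

Hence, for large $R$, the event in (7) occurs with some $i\le n$ with probability at least $c_0$. Since $d_H(x_{i-1},x_i)\le D(g_i)$, we obtain $n\,\mu(D>R)\ge c_0$. As $n\lesssim R^\beta$, this proves the bound for $D$. The bound for word length follows from $D(g)\lesssim1+\|g\|$. ∎

### Proof of Theorem 1(b)

Fix $R\geq 1$ with $\theta(R)\le1/32$, and put $T=\mu(D>3R)$. We may assume $T>0$. For each $g$ with $D(g)>3R$, choose $H(g)$ with $d_{H(g)}(o,go)>3R$.

Call an index $i$ *large* if $D(g_i)>3R$, and then put $H^{(i)}=w_{i-1}H(g_i)$. Call a large index *successful* if
$$d_{H^{(i)}}(o,x_{i-1})\le R\qquad\text{and}\qquad\sup_{k\ge i}d_{H^{(i)}}(x_i,x_k)\le R.$$
Condition on $g_i$. The element $w_{i-1}^{-1}$ has law $\check\mu^{*(i-1)}$, so by (4) the first requirement fails with probability at most $\theta(R)$. The same is true of the second.

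By Markov's inequality, the number of unsuccessful large indices $i\le n$ exceeds $Tn/4$ with probability at most $8\theta(R)\le1/4$. By the law of large numbers, with probability tending to $1$ there are at least $3Tn/4$ large indices $i\le n$, and $\max_{i\le n}|w_i|\le L_n:=2n\,\mathbb E|g_1|$.

Distinct successful indices have distinct horoballs, because every step after a successful index $i$ has $d_{H^{(i)}}$-length at most $2R$. For a successful $i$, the triangle inequality gives $x_\infty\in B_{H^{(i)}}(R)$ and $d_{H^{(i)}}(o,x_i)\ge1$. By (3), the latter implies $d(o,H^{(i)})\le|w_i|$. Therefore, for large $n$,
$$\nu\big(Z_{R,L_n}\ge Tn/2\big)\ge\tfrac12.$$
Since $\nu\ll\lambda$, this set has $\lambda$-measure at least some $c_1>0$ independent of $R$ and $n$. By (5), $c_1Tn/2\lesssim nR^{-\beta}$, so $T\lesssim R^{-\beta}$. ∎

## 4. Proof of Theorem 2

Assume that $\mu$ is admissible with finite first moment. Then it has finite entropy, by (PS1), and $\ell=\lim\mathbb E|w_n|/n>0$. We need a deviation inequality. Estimates of this kind are known (compare [Ch]), and we include a direct proof.

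**Lemma 10.** $\mathbb E|w_n|\le n\ell+O(1)$.

*Proof.* *Step 1.* Let $\check x_i$ denote the $\check\mu$-walk. We claim that for each $s\geq 0$,
$$K_s:=\sup_{y\in X}\ \sum_{i\ge0}\mathbb P\big((o|y)_{\check x_i}\le s\big)<\infty. \tag{8}$$
Let $V=\{x:(o|y)_x\le s\}$. For $x,x'\in V$,
$$(o|x')_x+(y|x')_x=d(x,x')+(o|y)_x-(o|y)_{x'}\ge d(x,x')-s.$$
Choose $t$ with $\psi(t)\le1/8$. Then choose $k$ such that, with probability at least $3/4$, we have $d(o,\check x_i)>2t+s$ for all $i\ge k$. By Lemma 7 and the displayed inequality, a walk started in $V$ has probability at least $1/2$ of avoiding $V$ from time $k$ onwards. By the strong Markov property, the expected number of visits to $V$ is at most $2k$. This proves (8).

*Step 2.* Choose $s>0$ with $\psi(s)\le1/2$, and put $s'=s+\log2$. Fix $z\in X$, and let $\sigma$ be the first $i$ with $(z|x_i)_o>s$. Then $\mathbb P(\sigma<\infty)\le1/2$, and $(z|x_\sigma)_o\le s+|g_\sigma|$ when $\sigma<\infty$. If $(z|x_\sigma)_o>s'$, then (1) forces $(x_{\sigma-1}|x_\sigma)_o\le s'$.

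Now $(x_{i-1}|x_i)_o=(o|g_io)_{w_{i-1}^{-1}o}$. Conditioning on $g_i$ and using (8), we get
$$\mathbb E\big[(z|x_\sigma)_o;\ \sigma<\infty\big]\le s'+\sum_{i\ge1}\mathbb E\big[|g_i|;\ (x_{i-1}|x_i)_o\le s'\big]\le s'+K_{s'}\mathbb E|g_1|=:K.$$

*Step 3.* Let $M_n=\sup_{z\in X}\max_{k\le n}\mathbb E(z|x_k)_o$, which is finite. If $\sigma>k$, then $(z|x_k)_o\le s$. If $\sigma\le k$, the triangle inequality gives
$$(z|x_k)_o\le(z|x_\sigma)_o+(z|x_k)_{x_\sigma}.$$
By the strong Markov property, $M_n\le s+K+M_n/2$. Thus $M_n\le M:=2(s+K)$ for all $n$.

It follows that $\mathbb E|w_{n+k}|\ge\mathbb E|w_n|+\mathbb E|w_k|-2M$. So the sequence $\mathbb E|w_n|-2M$ is superadditive, and is therefore at most $n\ell$. ∎

*Proof of Theorem 2.* Let $G(g)=\sum_{k\ge0}\mu^{*k}(g)$. The Green length $d_G(g)=-\log(G(g)/G(e))$ is subadditive. For a transient walk of finite entropy, $\mathbb E\,d_G(w_k)/k\to h$, by Blachère–Haïssinsky–Mathieu [BHM]. Hence $\mathbb E\,d_G(w_k)\ge kh$ for every $k$.

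Consider the probability measures
$$m_n=\frac1n\sum_{k=1}^n\mu^{*k},\qquad \pi_n(g)=\frac{e^{-(\delta+1/n)|g|}}{Q_n}.$$
By (PS1), the normalizing constant satisfies $Q_n\lesssim n$. Also $m_n\le G/n$. Using Lemma 10, we bound their relative entropy:
$$\begin{aligned}
\sum_gm_n(g)\log\frac{m_n(g)}{\pi_n(g)}
&\le\log\frac{G(e)Q_n}{n}+\frac1n\sum_{k=1}^n\Big(\big(\delta+\tfrac1n\big)\mathbb E|w_k|-\mathbb E\,d_G(w_k)\Big)\\
&\le O(1)+(\delta\ell-h)\frac{n+1}2 .
\end{aligned}$$

Suppose $h\ge\delta\ell$. Then these relative entropies are bounded. The images of $m_n$ and $\pi_n$ in the compact space $\overline X$ converge weakly to $\nu$ and $\lambda$ respectively. Relative entropy does not increase under push-forward, and it is jointly lower semicontinuous. So $\nu$ has finite relative entropy with respect to $\lambda$, and $\nu\ll\lambda$.

Thus $\nu\perp\lambda$ implies $h<\delta\ell$. Under a finite first moment, $\nu$ is exact dimensional with dimension $h/\ell$, by Tanaka [Ta]. Hence $\dim\nu<\delta$. ∎

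## 5. Proof of Theorem 3

Put
$$k_g(\xi)=(o|\xi)_{go},\qquad u_g(\xi)=e^{-2\delta k_g(\xi)}.$$
Then $k_g(\xi)=d(go,[o,\xi))+O(1)$ and $\rho(go,\xi)=e^{k_g(\xi)-|g|}$. By (PS2),
$$u_g\,\lambda=e^{-\delta|g|}\,g\lambda. \tag{9}$$
Let $\Lambda_c$ be $\Lambda$ with the parabolic points removed. It has full $\lambda$-measure. We will write the constant function $1$ on $\Lambda_c$ as a positive combination of the $u_g$.

### 5.1. A clock that slows down in the cusps

Take $a$ from Lemma 6(b), and set
$$\alpha=\frac{2\delta-a}{3},\qquad\omega(q)=e^{-\alpha d(q,\Gamma o)},\qquad\tau(x)=\int_{[o,x]}\omega,\qquad\tau(g)=\tau(go).$$
For $t\le(x|y)_o$, the points of $[o,x]$ and $[o,y]$ at distance $t$ from $o$ are $O(e^{t-(x|y)_o})$ apart, by CAT$(-1)$ comparison. Since $\omega$ is Lipschitz and $0<\omega\le1$,
$$\tau(x)-\tau(y)\le d(o,x)-(x|y)_o+O(1)\le d(x,y)+O(1). \tag{10}$$
By (G3), each horoball crossing contributes $O(1)$ to $\tau$. By (G1), $\omega$ is bounded below on the part of $Y$ outside the horoballs.

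For $n\ge1$, put
$$S_n=\{g\in\Gamma:|\tau(g)-n|\le b\},$$
where $b\ge1$ is a large constant. Each $g$ lies in at least one and at most $2b+1$ of these sets.

For each $g$, choose $\xi_g\in\Lambda_c$ with $k_g(\xi_g)=O(1)$. This is possible by (1): for two fixed distinct points $\eta_1,\eta_2\in\Lambda_c$, one of $g\eta_1$ and $g\eta_2$ will do.

**Lemma 11.** *For $b$ large enough, there is $C_1\geq 1$ such that the following hold for all $n\ge1$ and $\xi\in\Lambda_c$.*

*(i) Some $g\in S_n$ has $k_g(\xi)\le C_1$.*

*(ii) $\sum_{g\in S_n}e^{-(2\delta-\alpha)k_g(\xi)}\le C_1$.*

*(iii) If $g\in S_n$ and $\gamma\in S_i$ with $i<n$, then*
$$\min\big\{1,\ |\log u_\gamma(\xi)-\log u_\gamma(\xi_g)|\big\}\le C_1e^{k_g(\xi)-(n-i)}.$$

*Proof.* (i) The ray $[o,\xi)$ leaves every horoball that it enters, so $\tau\to\infty$ along it. Take the point of the ray where $\tau=n$. If it lies in a horoball, move back to the entry point, which changes $\tau$ by $O(1)$. By (G1), some $go$ is within bounded distance of the resulting point. By (10), $g\in S_n$ if $b$ is large enough.

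(ii) Note that $2\delta-\alpha=a+2\alpha$. For $g\in S_n$ and $q\in[o,\xi)$, we have $d(q,go)\ge d(q,\Gamma o)$. By (10), we also have $d(q,go)\ge|\tau(q)-n|-O(1)$. Hence
$$e^{-(2\delta-\alpha)k_g(\xi)}\lesssim\int_{[o,\xi)}e^{-(a+2\alpha)d(q,go)}\,dq\lesssim\int_{[o,\xi)}e^{-a\,d(q,go)}\,e^{-\alpha|\tau(q)-n|}\,\omega(q)\,dq.$$
Sum over $g$ using Lemma 6(b), and substitute $d\tau=\omega\,dq$. The result is at most a constant times $\int_{\mathbb R}e^{-\alpha|t-n|}dt=2/\alpha$.

(iii) We have
$$\frac{u_\gamma(\xi)}{u_\gamma(\xi_g)}=\Big(\frac{\rho(\gamma o,\xi_g)}{\rho(\gamma o,\xi)}\Big)^{2\delta}.$$
By the triangle inequality, $\rho(\gamma o,\xi_g)$ and $\rho(\gamma o,\xi)$ both differ from $\rho(\gamma o,go)$ by $O(e^{k_g(\xi)-|g|})$. By (10), $\rho(\gamma o,go)\gtrsim e^{n-i-|g|}$. This proves the claim when $e^{k_g(\xi)-(n-i)}$ is below a small constant. Otherwise the claim is trivial for large $C_1$. ∎

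Integrating (ii) and using (9), we obtain
$$\sum_{g\in S_n}e^{-\delta|g|}\le C_1. \tag{11}$$

### 5.2. Construction of the measure

For a small $\varepsilon>0$, define functions on $\Lambda_c$ by
$$F_0=1,\qquad V_n=\sum_{g\in S_n}F_{n-1}(\xi_g)\,u_g,\qquad F_n=F_{n-1}-\varepsilon V_n.$$

**Lemma 12.** *There are $A\ge1$ and $0<\varepsilon<1/A$ such that $F_{n-1}>0$ and $A^{-1}F_{n-1}\le V_n\le AF_{n-1}$ for all $n\geq 1$.*

*Proof.* Put $A=\max\{e^\alpha C_1,\ e^{\alpha+(2\delta+\alpha)C_1}\}$. Choose $\varepsilon$ so that $\eta:=2\varepsilon A$ satisfies $\eta\le1/3$ and $2C_1\eta\le\alpha$. Write $v_i=V_i/F_{i-1}$, and assume inductively that $A^{-1}\le v_i\le A$ for $i<n$. Then $F_i=F_{i-1}(1-\varepsilon v_i)>0$ for these $i$.

Fix $g\in S_n$ and $\xi\in\Lambda_c$, and put $k=k_g(\xi)$. For a positive function $\phi$, write $\operatorname{osc}\phi=|\log\phi(\xi)-\log\phi(\xi_g)|$. Put $\Delta_i=\operatorname{osc}F_i$, so that $\Delta_0=0$.

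On the range $e^t\le A$, the function $t\mapsto\log(1-\varepsilon e^t)$ is $\eta$-Lipschitz and takes values in $[-\eta,0]$. Therefore
$$\operatorname{osc}(1-\varepsilon v_i)\le\eta\min\{1,\ \Delta_{i-1}+\operatorname{osc}V_i\}.$$
The function $V_i$ is a positive combination of the $u_\gamma$ with $\gamma\in S_i$. So Lemma 11(iii) gives
$$\Delta_i\le\Delta_{i-1}+\eta\min\{1,\ \Delta_{i-1}+C_1e^{k-n+i}\}\qquad(1\le i<n).$$

Since $2(1+\eta)\le e$, induction on $i$ gives $\Delta_i\le2\eta C_1e^{k-n+i}$. In particular $\Delta_i\le2\eta C_1$ when $i\le n-k$. There are at most $k$ indices with $n-k<i<n$, and each adds at most $\eta$. Thus
$$\Delta_{n-1}\le\eta(2C_1+k)\le\alpha(1+k).$$

This holds for every $g\in S_n$, so
$$e^{-\alpha}\sum_{g\in S_n}e^{-(2\delta+\alpha)k_g(\xi)}\le v_n(\xi)\le e^{\alpha}\sum_{g\in S_n}e^{-(2\delta-\alpha)k_g(\xi)}.$$
Parts (i) and (ii) of Lemma 11 now give $A^{-1}\le v_n\le A$. ∎

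By Lemma 12, $0<F_n\le e^{-cn}$ with $c=\varepsilon/A$. Hence $\varepsilon\sum_nV_n=1$ on $\Lambda_c$. Define
$$\mu(g)=\varepsilon\,e^{-\delta|g|}\sum_{n:\ g\in S_n}F_{n-1}(\xi_g)>0.$$
By (9), $\sum_g\mu(g)\,g\lambda=\lambda$. Comparing total masses shows that $\mu$ is a probability measure. By uniqueness of the stationary measure, $\nu=\lambda$. Moreover,
$$\mu(g)\lesssim e^{-cn}e^{-\delta|g|}\qquad(g\in S_n). \tag{12}$$

### 5.3. Tails and moments

We claim that
$$\sum_{g\in S_n,\ D(g)>R}e^{-\delta|g|}\lesssim n^2R^{-\beta}\qquad(n\ge1,\ R>0). \tag{13}$$
For bounded $R$ this follows from (11). For large $R$, the segment $[o,go]$ crosses a horoball along a length of at least $2\log R-O(1)$. Apply (G1) at the entry and exit points. This gives a factorization $g=\gamma p\gamma'$, with $p$ in some $P_j$, such that
$$|g|=|\gamma|+|p|+|\gamma'|+O(1),\qquad|p|\ge2\log R-O(1).$$
By (10), applied from both ends of $[o,go]$, and by $\Gamma$-invariance of $\omega$, we have $\tau(\gamma),\tau(\gamma')\le n+O(1)$. By (11), the sum of $e^{-\delta|\gamma|}$ over such $\gamma$ is $O(n)$, and likewise for $\gamma'$. By (PS1), the sum of $e^{-\delta|p|}$ over such $p\in P_j$ is $O(R^{-\beta_j})$. This proves (13).

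From (12) and (13) we get $\mu(D>R)\lesssim R^{-\beta}$.

Now let $g\in S_n$. The part of $[o,go]$ outside the horoballs has length $O(n)$. Since the horoballs are at least $1$ apart, there are $O(n)$ crossings. Each crossing has length $t$ with $e^{t/2}\lesssim D(g)$. So $g$ has relative length $O(n)$, and $|g|\lesssim n\log(2+D(g))$. By (11)–(13), $\mu$ has a finite exponential moment in the relative metric and a finite first moment.

Finally, suppose that $X=\mathbb H^N$ or that $\Gamma$ is a lattice. Then
$$\|p\|\lesssim e^{|p|/2}\qquad(p\in P_j). \tag{14}$$
Indeed, in the first case $d_{H_j}$ is a Euclidean metric on $\partial X\setminus\{\zeta_{H_j}\}$, and $P_j$ acts cocompactly on an affine subspace by Bieberbach's theorem. In the second case $P_j$ acts cocompactly on all of $\partial X\setminus\{\zeta_{H_j}\}$. There $d_{H_j}$ is bi-Lipschitz to the Carnot–Carathéodory length metric, by homogeneity. In both cases the Švarc–Milnor lemma gives, for a fixed boundary point $\xi\neq\zeta_{H_j}$,
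$$\|p\|\lesssim1+d_{H_j}(\xi,p\xi)\lesssim1+d_{H_j}(o,po)\lesssim e^{|p|/2}.$$

By (G1) and (14), each crossing of $[o,go]$ costs word length $O(D(g))$, and the rest of the segment costs $O(n)$. Hence $\|g\|\lesssim nD(g)$ on $S_n$. By (12) and (13),
$$\mu(\|g\|>R)\lesssim\sum_{n\ge1}e^{-cn}n^2(R/n)^{-\beta}\lesssim R^{-\beta}.$$
The matching lower bounds on both tails follow from Theorem 1(a). This completes the proof of Theorem 3. ∎
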